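# Conductors of critical curves and the Betti numbers of the Milnor fibre

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a function with one-dimensional critical locus, Siersma and Tibăr bound the lower Betti number of the Milnor fibre by a sum over the components of the critical curve of an admissible deformation. We subtract from their bound an explicit term determined by the dualizing module of that curve. For simple transversal types we compute the Betti number exactly, with no hypothesis on the curve. We also bound the top Betti number from below by the colength of a conductor. This proves Fernández de Bobadilla's conjecture on the smoothness of the critical locus.

## 1. Introduction

### 1.1 Known results

Let $\hat f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$, $n\ge2$, have a one-dimensional critical locus and Milnor fibre $F$. Let $f$ be an admissible deformation of $\hat f$ in the sense of [ST], that is, a small deformation on the Milnor ball which is topologically trivial along the boundary. The choice $f=\hat f$ is allowed; we call it the *local case*.

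Let $\Sigma=\bigcup_i\Sigma_i$ be the reduced one-dimensional part of the critical locus of $f$. As in [ST], we assume $f(\Sigma)=0$. Outside finitely many points, the degree $n-1$ rational cohomology of the transversal Milnor fibre forms a local system $L_i$ of rank $\mu_i$ on $\Sigma_i$. Its monodromy is the *vertical monodromy*. Let $K_i$ be its space of global sections, and put $k_i=\dim K_i$. Let $\mathcal A_q$ be the Milnor fibre of $f$ at $q$.

The main bounds of Siersma and Tibăr [ST, Theorems 4.4 and 4.6] are

$$b_{n-1}(F)\le\sum_i k_i, \tag{1}$$

$$b_{n-1}(F)\le\sum_{q\in Q}b_{n-1}(\mathcal A_q)\quad\text{if } Q \text{ meets every }\Sigma_i. \tag{2}$$

They state (1) with the number $\min_w\dim\operatorname{coker}(A_w-I)\ge k_i$, where the $A_w$ are vertical monodromies. Their proof gives the form above. The local case of (1) is due to Siersma [Si2].

Maxim, Păunescu and Tibăr [MPT] and Saito [S4] extended (1) to critical loci of any dimension, and described the lowest cohomology group by gluing local groups. For curves their upper bound is again (1). Sharper results are known in special situations.

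- If $\Sigma$ is a smooth germ, then $b_{n-1}(F)\le\mu_1-1$ unless $f$ is a $\mu$-constant family (Lê–Massey [LM]). De Jong [dJ] treated the transversal types $A_2,A_3,D_4,E_6,E_7,E_8$ along a smooth line.
- If $\Sigma$ is a complete intersection germ and the transversal type is $A_1$, then $b_{n-1}(F)\le1$ and its value is known (Siersma [Si1]; see also [vS]).
- For weighted homogeneous $f$ there are formulas in terms of defects of linear systems [Li, Di]. For cuspidal plane curves these can be expressed by syzygies [Kl].

For the top Betti number, Massey's lower bound [Ma2] amounts in the local case to $b_n(F)\ge\sum k_i-b_{n-1}(F)$. Little is known about germs with $b_n(F)=0$ [ST, §5.5]. **Bobadilla's conjecture** [Ma1] states that $\Sigma$ is smooth if it is irreducible, $b_n(F)=0$ and $b_{n-1}(F)=\mu_1$. To my knowledge only special cases have been proved; see [HM].

### 1.2 Two invariants

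Write $\mathbf e(\gamma)=\exp(2\pi\sqrt{-1}\gamma)$. For $\gamma\in\mathbb Q$, let $\varphi(\gamma)$ be the degree of $\mathbf e(\gamma)$ over $\mathbb Q$, that is, Euler's function of the denominator of $\gamma$.

Let $\alpha_i$ be the minimal exponent (smallest spectral number) of the transversal singularity along $\Sigma_i$. It satisfies $0<\alpha_i\le n/2$. For a weighted homogeneous singularity of degree one it is the sum of the weights. Put
$$C_\alpha=\bigcup_{\alpha_i=\alpha}\Sigma_i,\qquad C_{\le\alpha}=\bigcup_{\alpha_i\le\alpha}\Sigma_i .$$

Let $D$ be a reduced curve germ with $r(D)$ branches $b$, each parametrized by a uniformizer $\tau$. Its conductor is $\mathfrak c=\bigoplus_b\tau^{c_b}\mathbb C\{\tau\}$. Its dualizing module $\omega_D$ consists of the tuples $\eta=(\eta_b)$ of meromorphic forms such that
$$\sum_b\operatorname{Res}(h\eta_b)=0\quad\text{for all }h\in\mathcal O_D .$$
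Such an $\eta_b$ has a pole of order at most $c_b$. Let $\operatorname{lead}_D(\eta)\in\mathbb C^{r(D)}$ be the vector of coefficients of $\tau^{-c_b}d\tau$.

For a subcurve $C\subset D$, extension by zero embeds $\omega_C$ in $\omega_D$. Define
$$\nu(C,D)=\dim\operatorname{lead}_D(\omega_C),\qquad \nu(D)=\nu(D,D).$$
Conductor exponents cannot increase on passing to a subcurve, and $\operatorname{lead}_C$ kills $\mathfrak m\,\omega_C$. Hence
$$\nu(C,D)\le\nu(C)\le\min\{r(C),\operatorname{type}(C)\},$$
where $\operatorname{type}(C)=\dim\omega_C/\mathfrak m\omega_C$ is the Cohen–Macaulay type. If $D$ is Gorenstein, a generator of $\omega_D$ has pole order exactly $c_b$ on each branch. In that case $\nu(D)=1$, and $\nu(C,D)=0$ for $C\ne D$. We write $\nu_q$ for the invariant of the germs at $q$.

### 1.3 New results

Let $R_\alpha$ be the set of $i$ such that $\alpha_i=\alpha$ and the vertical monodromy is trivial on the generalized $\mathbf e(\alpha)$-eigenspace of the transversal Milnor monodromy.

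Call $q\in\Sigma_i$ a *jump point* if $\Sigma$ is smooth at $q$ and the restriction of $f$ to some smooth hypersurface transverse to $\Sigma$ at $q$ has an isolated singularity of minimal exponent $<\alpha_i$.

**Theorem A.** *Let $f$ be any admissible deformation, with any transversal types. For each $\alpha$ choose a finite set $Q_\alpha\subset C_\alpha$ meeting every $\Sigma_i$ with $i\in R_\alpha$. Let $N_\alpha$ be the sum of $\nu_q(C_\alpha,C_{\le\alpha})$ over those $q\in Q_\alpha$ which are not jump points. Then*
$$b_{n-1}(F)\ \le\ \sum_i k_i-\sum_\alpha\varphi(\alpha)\max\{0,\ |R_\alpha|-N_\alpha\}.$$

This is never weaker than (1). The gain can be arbitrarily large, and the new bound is attained in the examples of §7. Applied at a point $q$, the theorem also bounds the terms of (2).

**Corollary.**

1. *In the local case, suppose all branches have the same transversal type, with Milnor number $\mu$ and with characteristic polynomial irreducible over $\mathbb Q$. Examples are $A_{p-1}$ with $p$ prime, and $E_8$. Then, whatever the number of branches,*
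$$b_{n-1}(F)\le\mu\,\nu(\Sigma)\le\mu\operatorname{type}(\Sigma).$$
2. *In the local case, suppose $\Sigma$ is reducible, and is either Gorenstein or a union of smooth branches. Then $b_{n-1}(F)<\sum\mu_i$.*
3. *Suppose the transversal types are simple, and every $\Sigma_i$ contains a smooth point of $\Sigma$ where a transversal slice has finite Milnor number $>\mu_i$. Then $b_{n-1}(F)\le\sum(\mu_i-\varphi(\alpha_i))$.*

For simple (ADE) transversal types we determine the defect of (1) completely. Consider the local case. Near each point of $\Sigma\setminus0$ there are coordinates $(x,y_1,\dots,y_n)$ in which $f=g(y)$, with $g$ weighted homogeneous of degree one. The space $\Omega_g=\Omega^n/dg\wedge\Omega^{n-1}$ is graded by weight, where $dy_j$ has the weight of $y_j$. We will see that its graded pieces $\Omega_g^\gamma$ glue to local systems $\Lambda^\gamma$ on $\Sigma\setminus0$.

Let $J^\gamma$ consist of the germs at $0$ of holomorphic $(n+1)$-forms which, in each such chart, equal $dx\wedge\theta$ with the class of $\theta$ in $\Omega_g$ involving only weights $\ge\gamma$. The weight $\gamma$ component is a $\Lambda^\gamma$-valued 1-form. Taking its cohomology class gives a map
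$$\operatorname{res}_\gamma:J^\gamma\to H^1(\Sigma\setminus0,\Lambda^\gamma).$$

**Theorem B.** *Consider the local case, with $\Sigma$ arbitrary.*

*(a) If all transversal types are simple, then*
$$b_{n-1}(F)=\sum_\gamma\dim\operatorname{coker}\operatorname{res}_\gamma=\sum_ik_i-\sum_\gamma\operatorname{rank}\operatorname{res}_\gamma .$$

*(b) Suppose all transversal types are $A_1$. Along the branch $z_b(\tau)$, write the adjugate of the Hessian matrix of $f$ as $\Delta_b(\tau)\,z_b'(\tau)z_b'(\tau)^T$. Then $\operatorname{ord}\Delta_b\ge2c_b$, and*
$$H^{n-1}(F;\mathbb C)\cong\{w\in\operatorname{lead}_\Sigma(\omega_\Sigma):\ w_b=0\text{ whenever }\operatorname{ord}\Delta_b>2c_b\}.$$

**Theorem C.** *In the local case, with any transversal types, let $\alpha=\min\alpha_i$ and $C=C_\alpha$. Let $\ell=\dim\mathcal O_C/\mathfrak c$ be the colength of the conductor of $C$. Then*
$$b_n(F)\ \ge\ \max\{\ell,\ 2\ell-r(C)+\nu(C)\}.$$
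*In particular, if $b_n(F)=0$, then exactly one branch attains $\min\alpha_i$, and that branch is smooth.*

Thus **Bobadilla's conjecture holds for every $n$**, even without its hypothesis on $b_{n-1}$. Massey showed that $b_n(F)=0$ and $b_{n-1}(F)=\sum\mu_i$ force $\Sigma$ to be irreducible, so his "beta conjecture" [Ma1] follows as well. For Gorenstein $C$, Theorem C says that $b_n(F)$ is at least the Milnor number $2\delta(C)-r(C)+1$ of $C$.

The proofs rest on one inequality (Proposition 3): a canonical twisted 1-form on each branch has pole order at least the conductor exponent. The idea of extracting geometry from the lowest Hodge piece of the vanishing cycles comes from Schnell and Yang's theorem that centres of minimal exponent are normal [SY].

## 2. Tools

### 2.1 Vanishing cycles

Let $P$ be the perverse sheaf of vanishing cycles of $f$, so that $\mathcal H^k(P)_q=\tilde H^{n+k}(\mathcal A_q;\mathbb Q)$. Isolated critical points contribute only to $H^n(F)$. The decomposition [ST, (3.3)] therefore gives

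$$H^{n-1}(F;\mathbb Q)=\mathbb H^{-1}(\Sigma,P)=\Gamma(\Sigma,\mathcal H^{-1}P)\ \subset\ \bigoplus_iK_i. \tag{3}$$

The inclusion holds because, by perversity, $\mathcal H^{-1}P$ has no nonzero sections with finite support. The Milnor monodromy $T$ acts on $P$, hence on these spaces. A subscript $\lambda$ denotes its generalized $\lambda$-eigenspace after complexification.

### 2.2 Facts about Hodge modules

Fix $q\in\Sigma$ and a small ball $X$ around it. The index $b$ runs over the branches of $(\Sigma,q)$. We write $\Sigma_b^*$ for the punctured branch and $\alpha_b$ for its transversal minimal exponent. We identify left and right $\mathcal D_X$-modules using a holomorphic volume form.

Let $\mathcal B=\bigoplus_{j\ge0}\mathcal O_X\partial_t^j\delta$ be the direct image of $\mathcal O_X$ under the graph embedding of $f$. Put $F_p\mathcal B=\bigoplus_{j\le p}\mathcal O_X\partial_t^j\delta$. The Kashiwara–Malgrange filtration $V^\bullet\mathcal B$ is a decreasing, discrete, exhaustive filtration by $\mathcal D_X$-submodules, with $\partial_tt-\beta$ nilpotent on $\operatorname{gr}_V^\beta\mathcal B$. We use the following known results.

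**(H1)** ([S1], [S2, §2].) For $\beta\in[0,1)$, put $\mathcal M^\beta=\operatorname{gr}^\beta_V\mathcal B$ with the induced filtration $F_\bullet$. Up to a shift of $F_\bullet$, this is the $\mathbf e(-\beta)$-summand of the filtered $\mathcal D$-module underlying the mixed Hodge module $\Phi$ of vanishing cycles. Its de Rham complex is $P_{\mathbf e(-\beta)}$. There are dualities
$$\mathbb D\Phi_{\ne1}\cong\Phi_{\ne1}(n),\qquad\mathbb D\Phi_1\cong\Phi_1(n+1),$$
which invert eigenvalues. Morphisms of mixed Hodge modules are strict for $F_\bullet$. All our constructions commute with the semisimple part of $T$, so strictness applies to each summand.

**(H2)** ([S3], [SY].) For $\gamma=p+\beta$ with $p\in\mathbb Z_{\ge0}$ and $\beta\in[0,1)$, put
$$\mathcal I^\gamma=\{h\in\mathcal O_X:\ h\partial_t^p\delta\in V^\beta\mathcal B+F_{p-1}\mathcal B\}.$$
This is the microlocal $V$-filtration. It is a decreasing, discrete, left-continuous filtration by ideals, with $\mathcal I^0=\mathcal O_X$. The minimal exponent of $f$ at $z$ is the largest $\gamma$ with $\mathcal I^\gamma_z=\mathcal O_{X,z}$. On $\Sigma_b^*$ it equals $\alpha_b$. For a weighted homogeneous isolated singularity $g$, the filtration induced on $\Omega_g$ is the filtration by weights $\ge\gamma$.

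Directly from the definitions,
$$\operatorname{gr}^F_p\mathcal M^\beta=\mathcal I^\gamma/\mathcal I^{>\gamma}, \tag{4}$$
and $\partial/\partial z_k$ acts on these graded pieces as multiplication by $-\partial f/\partial z_k$. If a section of $F_p\mathcal M^\beta$ is represented by $h\partial_t^p\delta+(\text{lower terms})\in V^\beta\mathcal B$, we call $h$ a *symbol* of it.

**(H3)** ([S1, §3.2], [S2, §§2–3].) Write $\mathcal M=\mathcal M^\beta$. Along $\Sigma_b^*$, the module $\mathcal M$ is the direct image of a filtered flat bundle $\mathcal V_b$, a summand of an admissible variation of mixed Hodge structure. The sections of $\mathcal M$ killed by the ideal of $\Sigma_b^*$ are the $\mathcal V_b$-valued 1-forms.

By regularity, such a form has moderate growth if it comes from a germ of $\mathcal M$ at $q$. In a multivalued flat frame it is then a series in terms $\tau^a(\log\tau)^kd\tau$ with $a\in\mathbb Q$. Its *order* is the least $a$ that occurs.

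Let $j$ be the inclusion of the complement of a hyperplane meeting $\Sigma\cap X$ only at $q$. There are morphisms, underlying morphisms of mixed Hodge modules,
$$\mathcal M_!:=j_!j^*\mathcal M\longrightarrow\mathcal M\longrightarrow j_*j^*\mathcal M=:\mathcal M_* .$$
The outer terms are direct sums over $b$ of modules $\mathcal M_{!,b}$ and $\mathcal M_{*,b}$, which are direct images from the normalization of $b$. Index $F_\bullet\mathcal V_b$ increasingly, compatibly with $F_\bullet\mathcal M$. If $F_{p-1}\mathcal V_b=0$, then:

- $F_p\mathcal M=\Omega^1\otimes F_p\mathcal V_b$ along $\Sigma_b^*$, and $F_{p-1}\mathcal M_{!,b}=F_{p-1}\mathcal M_{*,b}=0$;
- $F_p\mathcal M_{!,b}$ consists of the $F_p\mathcal V_b$-valued forms of order $>-1$;
- $F_p\mathcal M_{*,b}$ consists of the $F_p\mathcal V_b$-valued forms of order $\ge-1$.

Finally, a Hodge module supported at $q$ has the form $\iota_+H=H[\partial_z]$, with $F_k(\iota_+H)=\sum_aF_{k-|a|}H\cdot\partial_z^a$. Here $\iota$ is the inclusion of $q$, and $H$ is the degree zero de Rham cohomology.

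### 2.3 Residues

Put $\lambda=\mathbf e(\beta)$. By (H1), the local system $\mathcal V_b^\nabla$ of flat sections is dual to $L_\lambda|_{\Sigma_b^*}$. Therefore
$$E:=\bigoplus_bH^1(\Sigma_b^*,\mathcal V_b^\nabla)=\mathcal H^0(\mathrm{DR}\,\mathcal M_*)_q$$
is dual to $\bigoplus_bH^0(\Sigma_b^*,L_\lambda)$.

Let $\operatorname{res}:\mathcal M_q\to E$ send a section to its de Rham class. If $m$ is a $\mathcal V_b$-valued 1-form along $\Sigma_b^*$, then the branch $b$ contributes $\operatorname{Res}\langle s_b,m\rangle$ to the pairing of $s$ with $\operatorname{res}(m)$, up to a universal constant.

**Lemma 1.** *(a) The subspace $H^{n-1}(\mathcal A_q)_\lambda\subset E^\vee$ is the annihilator of $\operatorname{res}(\mathcal M_q)$.*

*(b) If $F_{p-1}\mathcal V_b=0$ and $F_p\mathcal V_b=\mathcal V_b$ for all $b$, then $\operatorname{res}(\mathcal M_q)=\operatorname{res}(F_p\mathcal M_q)$.*

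*Proof.* (a) The module $\mathcal M_q$ surjects onto its top de Rham cohomology $\mathcal H^0(P_{\bar\lambda})_q$. Consider the local cohomology sequence
$$\mathcal H^0(P_{\bar\lambda})_q\to E\to H^1(\iota^!P_{\bar\lambda})\to0.$$
Under $\mathbb DP_{\bar\lambda}\cong P_\lambda$, the dual of the second map is the restriction $\mathcal H^{-1}(P_\lambda)_q\to E^\vee$. Dualizing the sequence gives (a).

(b) The cokernel of $\mathcal M_!\to\mathcal M_*$ is $\iota_+E$. Since $F_{p-1}\mathcal M_*=0$, we have $F_p(\iota_+E)=F_pE$. Every class in $E$ is represented by forms with logarithmic poles, which have order $\ge-1$. So $F_pE=E$ by (H3).

The image of $\mathcal M\to\iota_+E$ is $\iota_+(\operatorname{res}\mathcal M_q)$. By strictness, its subspace $\operatorname{res}\mathcal M_q\subset F_p(\iota_+E)$ is the image of $F_p\mathcal M_q$. ∎

## 3. The conductor inequality

The operator $\partial_tt$ is $\mathcal D_X$-linear, and each germ in $\mathcal B/V^{>\beta}\mathcal B$ is killed by a nonzero polynomial in it. So this quotient is the direct sum of its generalized eigenspaces. The summand with eigenvalue $\beta$ is $\mathcal M^\beta$. We obtain a $\mathcal D_X$-linear map $\pi:\mathcal B\to\mathcal M^\beta$ extending the quotient map on $V^\beta\mathcal B$.

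For $\gamma=p+\beta$ define
$$m_\gamma=\pi(\partial_t^p\delta).$$
This is a section of $\mathcal M^\beta$ on a whole neighbourhood of $q$, although $\partial_t^p\delta$ need not lie in $V^\beta\mathcal B$ at $q$.

**Lemma 2.** *Along $\Sigma_b^*$ the following hold.*

*(a) If $\gamma<\alpha_b$, then $m_\gamma=0$ and $F_p\mathcal V_b=0$.*

*(b) If $\gamma<\alpha_b+1$, then $F_{p-1}\mathcal V_b=0$, and a section of $F_p\mathcal M^\beta$ with symbol $h$ equals $hm_\gamma$.*

*(c) If $\gamma=\alpha_b$, then $\Omega^1\otimes F_p\mathcal V_b$ is a line bundle generated by $m_\gamma$.*

*Proof.* If $k+\beta<\alpha_b$, then $\mathcal I^{>j+\beta}=\mathcal O_X$ along $\Sigma_b^*$ for all $0\le j\le k$. By induction on $j$, we get $F_k\mathcal B\subset V^{>\beta}\mathcal B$. Taking $k=p$ gives (a), and taking $k=p-1$ gives (b).

In case (c), we have $\mathcal I^\gamma=\mathcal O_X\ne\mathcal I^{>\gamma}$. By (4) and (b), the vector bundle $F_p\mathcal M^\beta=\Omega^1\otimes F_p\mathcal V_b$ is nonzero and is generated by $m_\gamma$. ∎

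Define $e_b\in\mathbb Q$ by requiring that **$m_{\alpha_b}$ has order $-e_b$ on the branch $b$**. Changing the volume form by a unit does not change $e_b$.

**Proposition 3.** *Let $b$ be a branch of $(C_\alpha,q)$.*

*(a) For every meromorphic germ $u(\tau)$ of order $\ge\lfloor e_b\rfloor$, some $h\in\mathcal I^\alpha_q$ restricts to $u$ on $b$ and to $0$ on all other branches of $C_{\le\alpha}$. Consequently*
$$e_b\ \ge\ c_b(C_{\le\alpha}).$$

*(b) Every $h\in\mathcal I_q^\alpha$ has order $\ge e_b-1$ on $b$.*

*Proof.* Write $\alpha=p+\beta$ and $\mathcal M=\mathcal M^\beta$.

(a) The form $um_\alpha$ has order $\ge\lfloor e_b\rfloor-e_b>-1$. By (H3) it lies in $F_p\mathcal M_{!,b}$. Its image $m\in F_p\mathcal M_q$ equals $um_\alpha$ on $\Sigma_b^*$ and vanishes on the other punctured branches.

Let $h\in\mathcal I^\alpha_q$ be a symbol of $m$. By Lemma 2(b,c), $h$ restricts to $u$ on $b$. On any other punctured branch $b'$, formula (4) gives $h\in\mathcal I^{>\alpha}$. If $\alpha_{b'}\le\alpha$, this ideal is proper at every point of $\Sigma_{b'}^*$, so $h$ vanishes on $b'$.

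Taking $u=\tau^{\lfloor e_b\rfloor}$ shows that $\lfloor e_b\rfloor\ge0$. Letting $u$ vary shows that $\tau^{\lfloor e_b\rfloor}\mathbb C\{\tau\}$, extended by zero, lies in the conductor of $C_{\le\alpha}$.

(b) The function $h$ is a symbol of a section of $F_p\mathcal M_q$. The image of that section in $F_p\mathcal M_{*,b}$ is $hm_\alpha$, which therefore has order $\ge-1$. ∎

**Proposition 4.** *Suppose $s\in H^{n-1}(\mathcal A_q)_{\mathbf e(\alpha)}$ vanishes on all branches with $\alpha_b<\alpha$. Then*
$$\eta(s):=\big(\langle s_b,m_\alpha\rangle\big)_{b\subset C_\alpha}\in\omega_{C_\alpha,q}.$$

*Proof.* Each component is single-valued and of moderate growth, hence meromorphic. For $h\in\mathcal O_{X,q}$, Lemma 1(a) says that $s$ annihilates $\operatorname{res}(hm_\alpha)$. Branches with $\alpha_b<\alpha$ contribute nothing because $s_b=0$. Branches with $\alpha_b>\alpha$ contribute nothing by Lemma 2(a). What remains is $\sum_{b\subset C_\alpha}\operatorname{Res}(h\,\eta(s)_b)=0$. ∎

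**Lemma 5.** *If $q$ is a jump point, then $e_b>0$ for the branch $b$ through $q$.*

*Proof.* Choose coordinates in which $\Sigma$ is the $x$-axis and the given slice is $\{x=0\}$. Put $g(y)=f(0,y)$ and $\alpha=\alpha_b$. Write $\tilde\alpha$ for the minimal exponent at the origin. By Proposition 3, $e_b\ge0$. Suppose that $e_b=0$.

For $k\ge2$, the critical locus of $f_k(x,y)=f(x^k,y)$ is the $x$-axis, because $g$ has an isolated singularity. The map $(x,y)\mapsto(x^k,y)$ is étale off $\{x=0\}$. Use the volume form $dx\wedge dy$ on both sides. If $m_\alpha=v(x)\,dx$ for $f$, then $m_\alpha=v(x^k)\,dx$ for $f_k$. Hence $e_b=0$ for $f_k$ too. By Proposition 3(a) with $u=1$, the ideal $\mathcal I^\alpha$ of $f_k$ contains a unit. Thus $\tilde\alpha(f_k)\ge\alpha$.

Minimal exponents are subadditive: $\tilde\alpha(g+h)\le\tilde\alpha(g)+\tilde\alpha(h)$ [MP, §6]. This follows from the Thom–Sebastiani theorem [MSS] and the restriction theorem [SY]. The germ $h=f_k-g$ is divisible by $x^k$, so either $h=0$ or $\tilde\alpha(h)=\operatorname{lct}(h)\le1/k$. Therefore $\alpha\le\tilde\alpha(g)+1/k$ for every $k\ge2$. This contradicts $\tilde\alpha(g)<\alpha$. ∎

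## 4. Proof of Theorem A and the Corollary

Use (3). Let $S_\alpha\subset H^{n-1}(F;\mathbb Q)$ consist of the sections which vanish on all $\Sigma_i$ with $\alpha_i<\alpha$. Let $G_\alpha$ be the cokernel of the projection $S_\alpha\to\bigoplus_{\alpha_i=\alpha}K_i$. The $S_\alpha$ filter $H^{n-1}(F;\mathbb Q)$, and the graded pieces are the images of these projections. Hence
$$b_{n-1}(F)=\sum_ik_i-\sum_\alpha\dim G_\alpha .$$

Fix $\alpha$ and put $\lambda=\mathbf e(\alpha)$. The action of $T$ on $G_\alpha$ is defined over $\mathbb Q$, so $\dim G_\alpha\ge\varphi(\alpha)\dim G_{\alpha,\lambda}$. It suffices to prove that $\dim G_{\alpha,\lambda}\ge|R_\alpha|-N_\alpha$.

For each $i\in R_\alpha$, choose a point $q(i)\in Q_\alpha\cap\Sigma_i$ and a branch $b=b(i)$ of $\Sigma_i$ at that point. Since $L_{i,\lambda}$ is constant, a basis of $K_{i,\lambda}$ is a flat frame of the dual of $\mathcal V_b$. So $e_b$ is an integer, and the linear form
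$$l_i:K_{i,\lambda}\to\mathbb C,\qquad s\mapsto\text{coefficient of }\tau^{-e_b}d\tau\text{ in }\langle s,m_\alpha\rangle$$
is nonzero. These forms define a surjection
$$l:\bigoplus_{\alpha_i=\alpha}K_{i,\lambda}\to\mathbb C^{R_\alpha}.$$

Now let $s\in S_{\alpha,\lambda}$ and $q=q(i)$. By Proposition 4, $\eta(s)\in\omega_{C_\alpha,q}$. Its pole order on $b$ is therefore at most $c_b=c_b(C_{\le\alpha})$. By Proposition 3 there are two cases.

- If $e_b>c_b$, then $l_i(s)=0$. By Lemma 5 this case includes every jump point, since $c_b=0$ there.
- If $e_b=c_b$, then $l_i(s)$ is the $b$-th coordinate of $\operatorname{lead}_{C_{\le\alpha}}(\eta(s))$.

So, for each $q\in Q_\alpha$, the vectors $(l_i(s))_{q(i)=q}$ span a space of dimension at most $\nu_q(C_\alpha,C_{\le\alpha})$. They vanish if $q$ is a jump point. Thus $\dim l(S_{\alpha,\lambda})\le N_\alpha$. Since $G_{\alpha,\lambda}$ surjects onto $\mathbb C^{R_\alpha}/l(S_{\alpha,\lambda})$, Theorem A follows. ∎

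*Remark.* The proof uses $F$ only through (3). For a critical locus of dimension $d<n$, Saito [S4, Theorem 1] gives the same description of $H^{n-d}(F)$, using the restriction of $f$ to a general affine subspace of codimension $d-1$ near the origin. So Theorem A, applied to that restriction, also bounds $b_{n-d}(F)$.

*Proof of the Corollary.* If $i\notin R_{\alpha_i}$, then $\mathbf e(\alpha_i)$ is an eigenvalue on the quotient of a fibre of $L_i$ by $K_i$. Hence $k_i\le\mu_i-\varphi(\alpha_i)$. Theorem A therefore implies
$$b_{n-1}(F)\le\sum_i\big(\mu_i-\varphi(\alpha_i)\big)+\sum_\alpha\varphi(\alpha)N_\alpha. \tag{5}$$

(1) Here $\mu=\varphi(\alpha)$. Take $Q_\alpha=\{0\}$ in (5).

(2) We may assume $k_i=\mu_i$ for all $i$. Take $\alpha=\max\alpha_i$. By Theorem A it suffices to show $\nu(C_\alpha,\Sigma)<r(C_\alpha)$. In the Gorenstein case this follows from §1.2.

If all branches are smooth, choose a linear form $x$ which is a uniformizer on each of them. Let $c\ge1$ be the largest $c_b(\Sigma)$ with $b\subset C_\alpha$. The identity $\sum_b\operatorname{Res}(x^{c-1}\eta_b)=0$ is a nontrivial linear relation on $\operatorname{lead}_\Sigma(\omega_{C_\alpha})\subset\mathbb C^{r(C_\alpha)}$.

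(3) By (5), it suffices to show that the given points are jump points. We use the following classical facts [AGV].

- An isolated singularity in $n$ variables is simple exactly when its minimal exponent exceeds $(n-1)/2$.
- In that case the exponent is $(n-1)/2+1/h$, where $h$ is the Coxeter number.
- The Coxeter number strictly decreases when a simple singularity deforms to one of smaller Milnor number.

Suppose the special slice had minimal exponent $\ge\alpha_i$. It would then be simple. It deforms to the transversal type, which has smaller Milnor number, so its exponent would be $<\alpha_i$. This is a contradiction. ∎

## 5. Proof of Theorem B

**(a)** All spectral numbers of simple singularities lie in the open interval $\big(\frac{n-1}2,\frac{n+1}2\big)$. Fix $\gamma=p+\beta$ in this interval. Then $\gamma<\alpha_b+1$ for all $b$, and no other transversal spectral number is congruent to $\gamma$ modulo $\mathbb Z$.

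In a chart where $f=g(y)$, the module $\mathcal B$ and its filtrations are pulled back from those of $g$. The Jacobian ideal of $g$ lies in $\mathcal I^{\alpha_b+1}\subset\mathcal I^{>\gamma}$. By (H2), $\mathcal I^\gamma$ therefore corresponds to the forms $dx\wedge\theta$ whose class has weights $\ge\gamma$.

Formula (4) and Lemma 2(b) now identify $F_p\mathcal V_b$ with the constant flat bundle with fibre $\Omega_g^\gamma$. Its rank is the full multiplicity of the eigenvalue $\mathbf e(-\gamma)$, so $F_p\mathcal V_b=\mathcal V_b$. This shows that the spaces $\Omega_g^\gamma$ glue to the local system $\Lambda^\gamma=\mathcal V_b^\nabla$. Identifying forms with functions, it also shows that $\operatorname{res}_\gamma(h)=\operatorname{res}(hm_\gamma)$ for $h\in J^\gamma$.

We obtain
$$\operatorname{im}\operatorname{res}_\gamma\ \subset\ \operatorname{res}(\mathcal M^\beta_0)=\operatorname{res}(F_p\mathcal M^\beta_0)\ \subset\ \operatorname{im}\operatorname{res}_\gamma .$$
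The equality is Lemma 1(b). For the last inclusion, a section of $F_p\mathcal M_0^\beta$ has a symbol $h\in\mathcal I_0^\gamma\subset J^\gamma$, and it equals $hm_\gamma$ off the origin.

By Lemma 1(a), $\dim H^{n-1}(F)_{\mathbf e(\gamma)}=\dim\operatorname{coker}\operatorname{res}_\gamma$. By (3), no other eigenvalues occur. Summing over $\gamma$ gives the first formula. The second follows because $H^0$ and $H^1$ of a local system on a punctured disc have the same dimension.

**(b)** Here $\alpha=n/2$ and each $\mathcal V_b$ has rank one. Near a point of $\Sigma_b^*$, choose coordinates $(\tau,y)$ with $f=\sum y_j^2$. Let $U$ be the Jacobian matrix $\partial z/\partial(\tau,y)$ along $y=0$. Then $m_\alpha=\det U\,d\tau\otimes[dy]$, where $[dy]$ is flat.

Taking adjugates in
$$U^T\operatorname{Hess}(f)\,U=\operatorname{diag}(0,2,\dots,2)$$
gives $\Delta_b=2^n(\det U)^{-2}$. Hence $2e_b=\operatorname{ord}\Delta_b$, and Proposition 3 gives $\operatorname{ord}\Delta_b\ge2c_b$. Since $m_\alpha$ is single-valued, $\mathcal V_b$ has trivial monodromy exactly when $e_b\in\mathbb Z$.

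Let $W$ be the right-hand side in (b). Take $s\in H^{n-1}(F;\mathbb C)$. If $s_b\ne0$, then $\eta(s)_b$ has order exactly $-e_b$. Propositions 3 and 4 then force $e_b=c_b$. So $s\mapsto\operatorname{lead}_\Sigma\eta(s)$ is an injection into $W$.

Conversely, let $w=\operatorname{lead}_\Sigma(\xi)\in W$, with $\xi\in\omega_\Sigma$. Put $s_b=0$ if $w_b=0$. If $w_b\ne0$, then $e_b=c_b\in\mathbb Z$, and we choose the flat section $s_b$ so that $\langle s_b,m_\alpha\rangle$ has leading coefficient $w_b$. On every branch, $\langle s_b,m_\alpha\rangle-\xi_b$ then has order $\ge1-c_b$.

By Proposition 3, every $h\in\mathcal I_0^\alpha$ has order $\ge c_b-1$ on $b$. Therefore
$$\sum_b\operatorname{Res}\langle s_b,hm_\alpha\rangle=\sum_b\operatorname{Res}(h\xi_b)=0.$$
So $s$ annihilates $\operatorname{res}(F_p\mathcal M_0^\beta)$, where $p+\beta=n/2$. By Lemma 1, $s\in H^{n-1}(F;\mathbb C)$, and it maps to $w$. ∎

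## 6. Proof of Theorem C

If $C$ is smooth the bound is $0$, so assume that $C$ is singular. Take $q=0$.

For each $\beta$, the cokernel of $\mathcal M_!^\beta\to\mathcal M^\beta$ is $\iota_+H^\beta$, where $H^\beta=H^n(F)_{\mathbf e(-\beta)}$. For $\gamma=p+\beta$ put $H(\gamma)=\operatorname{gr}_p^FH^\beta$. By strictness and (4), $H(\gamma)$ is the quotient of $\mathcal I_0^\gamma/\mathcal I_0^{>\gamma}$ by the sum of two subspaces:

- the symbols of sections coming from $F_p\mathcal M^\beta_!$;
- the images of the operators $\partial/\partial z_k$.

The second subspace is represented by elements of the Jacobian ideal, which vanish on $C$.

**Step 1: indices $\gamma\le\alpha$.** If $\gamma<\alpha$, then $F_p\mathcal M_!^\beta=0$ by Lemma 2(a) and (H3). Restriction to $C$ therefore gives a surjection
$$H(\gamma)\to\mathcal I^\gamma\mathcal O_C/\mathcal I^{>\gamma}\mathcal O_C.$$
Summing over $\gamma<\alpha$, we get
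$$a:=\sum_{\gamma<\alpha}\dim H(\gamma)\ \ge\ \dim\mathcal O_C/\mathcal I^\alpha\mathcal O_C. \tag{6}$$

Now take $\gamma=\alpha$. We have $\mathcal I^{>\alpha}\mathcal O_C=0$. By (H3) and Lemma 2,
$$F_p\mathcal M_!^\beta=\mathfrak a\,m_\alpha,\qquad\text{where }\mathfrak a=\bigoplus_{b\subset C}\tau^{\lfloor e_b\rfloor}\mathbb C\{\tau\}.$$
The symbols of these sections restrict on $C$ to $\mathfrak a$, and $\mathfrak a\subset\mathfrak c$ by Proposition 3(a). So $H(\alpha)$ surjects onto $\mathcal I^\alpha\mathcal O_C/\mathfrak a$. Together with (6), this gives
$$a+\dim H(\alpha)\ \ge\ \dim\mathcal O_C/\mathfrak a\ \ge\ \ell. \tag{7}$$

In particular $b_n(F)\ge\ell$. Since $\ell=0$ only for a smooth germ, this already proves the last assertion of the theorem, and hence Bobadilla's conjecture.

**Step 2: a lower bound for $a$.** Let $\mathfrak c'\subset\mathcal O_C$ be the ideal of functions of order $\ge c_b-1$ on every branch $b$ of $C$. By Proposition 3, $\mathcal I^\alpha\mathcal O_C\subset\mathfrak c'$.

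Taking coefficients of $\tau^{c_b-1}$ embeds $\mathfrak c'/\mathfrak c$ in $\mathbb C^{r(C)}$. By the residue condition defining $\omega_C$, the image is orthogonal to $\operatorname{lead}_C(\omega_C)$. So $\dim\mathfrak c'/\mathfrak c\le r(C)-\nu(C)$, and (6) gives
$$a\ \ge\ \ell-r(C)+\nu(C). \tag{8}$$

**Step 3: duality.** Let $H_0\subset H^n(F)$ be the image of $H^0(\iota^!\Phi)\to H^0(\iota^*\Phi)$. It is a mixed Hodge substructure. The module $\iota_+H_0^\beta$ is the image of the sections of $\mathcal M^\beta$ supported at $0$.

If $p+\beta<\alpha$, all of $F_p\mathcal M^\beta$ is supported at $0$. Hence $H_0(\gamma)=H(\gamma)$ for $\gamma<\alpha$.

Duality exchanges $\iota^!$ and $\iota^*$, so $H_0$ inherits the self-dualities of (H1). In the usual decreasing indexing, $F_pH^\beta$ is $F^{n-p}$ if $\beta\ne0$, and $F^{n+1-p}$ if $\beta=0$. As for the spectrum of an isolated singularity, the dualities therefore read
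$$\dim H_0(\gamma)=\dim H_0(n+1-\gamma).$$
So the indices $\gamma>n+1-\alpha$ contribute at least $a$ to $b_n(F)$. They are disjoint from the indices $\gamma\le\alpha$, because $\alpha\le n/2$.

By (7) and (8),
$$b_n(F)\ \ge\ 2a+\dim H(\alpha)\ \ge\ 2\ell-r(C)+\nu(C).\qquad∎$$

## 7. Sharpness

We use the classical fact that $b_1(F)\ge m-1$ when a reduced germ has $m$ irreducible factors.

**Generic arrangements.** Let $f$ be a product of $d\ge3$ general linear forms on $\mathbb C^3$. Then $\Sigma$ consists of $\binom d2$ lines of type $A_1$ with trivial vertical monodromy, so (1) gives $\binom d2$. Translating the planes into general position, as in [ST, §5.4], leaves (1) unchanged. For that deformation (2) gives at best $\frac23\binom d2$, since each triple point contributes $2$ and lies on three lines.

The ideal of $\Sigma$ has a Hilbert–Burch matrix of size $d\times(d-1)$, so $\operatorname{type}(\Sigma)=d-1$. Theorem A gives $b_1(F)\le d-1$, which is the exact value.

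**A family that need not be weighted homogeneous.** Let $f=z\,g(x,y)$, where $g$ is any reduced plane curve germ with $r\ge2$ branches, other than a node. The $z$-axis has $k_i=r-1$ and $\alpha_i<1$. The plane curve $C_1=\{z=g=0\}$ has $r$ branches of type $A_1$ with trivial vertical monodromy, and $\nu(C_1)=1$. So (1) gives $2r-1$, while Theorem A gives $r$, which is again the exact value.

**The coordinate axes.** If $\Sigma$ is the union of the three axes in $\mathbb C^3$, then $c_b=1$, $\ell=1$, and $\operatorname{lead}_\Sigma(\omega_\Sigma)=\{w_1+w_2+w_3=0\}$.

For $f=x^2y^2+y^2z^2+z^2x^2$ we have $\operatorname{ord}\Delta_b=4$, and Theorem B gives $b_1(F)=0$. For $f=xyz$ we have $\operatorname{ord}\Delta_b=2$, and Theorem B gives $b_1(F)=2$. In the latter case Theorem C gives $b_2(F)\ge1$, which is an equality since $F\simeq S^1\times S^1$.

## References

- [AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps* I, II, Birkhäuser.
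- [Di] A. Dimca, Betti numbers of hypersurfaces and defects of linear systems, *Duke Math. J.* 60 (1990).
- [dJ] T. de Jong, Some classes of line singularities, *Math. Z.* 198 (1988).
- [HM] B. Hepler, D. Massey, Some special cases of Bobadilla's conjecture, *Topology Appl.* 217 (2017).
- [Kl] R. Kloosterman, Cuspidal plane curves, syzygies and a bound on the MW-rank, arXiv:1107.2043.
- [Li] A. Libgober, Alexander invariants of plane algebraic curves, *Proc. Sympos. Pure Math.* 40 (1983).
- [LM] Lê D. T., D. Massey, Hypersurface singularities and Milnor equisingularity, *Pure Appl. Math. Q.* 2 (2006).
- [Ma1] D. Massey, A new conjecture, a new invariant, and a new non-splitting result, arXiv:1410.3316.
- [Ma2] D. Massey, A lower bound on the top Betti number of the Milnor fiber, arXiv:2308.09776.
- [MP] M. Mustață, M. Popa, Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent, *Forum Math. Sigma* 8 (2020).
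- [MPT] L. Maxim, L. Păunescu, M. Tibăr, The vanishing cohomology of non-isolated hypersurface singularities, arXiv:2007.07064.
- [MSS] L. Maxim, M. Saito, J. Schürmann, Thom–Sebastiani theorems for filtered $\mathcal D$-modules and for multiplier ideals, *IMRN* (2020).
- [S1] M. Saito, Modules de Hodge polarisables, *Publ. RIMS* 24 (1988).
- [S2] M. Saito, Mixed Hodge modules, *Publ. RIMS* 26 (1990).
- [S3] M. Saito, Hodge ideals and microlocal $V$-filtration, arXiv:1612.08667.
- [S4] M. Saito, Lowest non-zero vanishing cohomology of holomorphic functions, arXiv:2008.10529.
- [Si1] D. Siersma, Singularities with critical locus a 1-dimensional complete intersection and transversal type $A_1$, *Topology Appl.* 27 (1987).
- [Si2] D. Siersma, Variation mappings on singularities with a 1-dimensional critical locus, *Topology* 30 (1991).
- [ST] D. Siersma, M. Tibăr, Milnor fibre homology via deformation, arXiv:1512.02840.
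- [SY] C. Schnell, R. Yang, Higher multiplier ideals, arXiv:2309.16763.
- [vS] D. van Straten, On the Betti numbers of the Milnor fibre of a certain class of hypersurface singularities, *Lecture Notes in Math.* 1273 (1987).
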